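# Finite-time singularities for the primitive equations with vertical viscosity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the primitive equations with vertical but no horizontal viscosity, also known as the hydrostatic Navier–Stokes equations, and prove that smooth solutions can break down in finite time. Using the hydrostatic Helmholtz projection and maximal regularity for the linearization at an unstable shear flow, we construct unforced solutions whose vertical velocity becomes unbounded at a prescribed rate. This holds in two and three dimensions, for no-slip, stress-free and mixed boundary conditions, for every rotation rate, and for arbitrarily small smooth data. By a second argument, we show that breakdown occurs for an open set of large symmetric data in three dimensions.

## 1. Introduction

The ocean and the atmosphere are thin layers of fluid, and their large-scale motion is close to hydrostatic balance. In the resulting model, the *primitive equations*, the vertical velocity has no evolution equation. It is recovered from incompressibility at the cost of one horizontal derivative.

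Horizontal eddy viscosity compensates for this loss. If one starts from the Navier–Stokes equations with isotropic viscosity, however, only vertical viscosity survives in the thin-layer limit. The purpose of this paper is to show that vertical viscosity does not prevent singularities.

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$, $I=(-\pi,\pi)$ and $N=\mathbb T^2\times I$, with coordinates $(x,z)$. We consider

$$
\left\{\begin{aligned}
\partial_t v+v\cdot\nabla_H v+w\,\partial_z v-\nu\partial_z^2v+fv^\perp+\nabla_H p&=0&&\text{in }N,\\
\partial_zp=0,\qquad \operatorname{div}_Hv+\partial_zw&=0&&\text{in }N,\\
w&=0&&\text{for }z=\pm\pi,\\
v=0\ \text{ for }z\in\Gamma_D,\qquad \partial_zv&=0&&\text{for }z\in\Gamma_N,\\
v(0)&=v_0 .
\end{aligned}\right.\tag{1.1}
$$

Here $v=(v_1,v_2)$ and $w$ are the horizontal and vertical velocities, $p$ is the pressure, $\nu>0$, and $f\in\mathbb R$ is the Coriolis parameter. The sets $\Gamma_D,\Gamma_N$ form an arbitrary partition of $\{-\pi,\pi\}$.

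We call data and solutions *analytic* if they are analytic in $x$; see Section 3. Every analytic datum generates a unique analytic solution on a maximal interval $[0,T_+(v_0))$. A real function $U\in C_c^\infty(I)$ is called *unstable* if

$$
\int_I\frac{dz}{(U(z)-c_0)^2}=0\quad\text{for some }c_0\in\mathbb C\text{ with }\operatorname{Im}c_0>0. \tag{1.2}
$$

Our main result reads as follows.

**Theorem 1.1 (Blow-up of the vertical velocity).** *Let $U$ be unstable, $\gamma\in(1/2,1)$, $m\in\mathbb N$ and $\varepsilon>0$. There is a smooth analytic datum $v_0$, independent of $x_2$, with*
$$\|v_0-(U,0)\|_{C^m(\overline N)}<\varepsilon,\qquad T_+=T_+(v_0)<\varepsilon,$$
*such that $v\in C^\infty([0,T_+)\times\overline N)\cap C([0,T_+]\times\overline N)$ and*
$$
C^{-1}(T_+-t)^{\gamma-1}\le\|w(t)\|_{L_\infty(N)}\le C(T_+-t)^{\gamma-1}
$$
*for $t$ close to $T_+$. In particular, $\|\nabla_Hv(t)\|_{L_\infty}\to\infty$. If $f=0$, then $v_2\equiv0$, so that $(v_1,w)$ solves the two-dimensional equations.*

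The proof is given in Section 5.

**Corollary 1.2.** *For every $\nu$, $f$, $m$ and every choice of boundary conditions, there are smooth data, arbitrarily small in $C^m$, whose solution blows up in an arbitrarily short time.*

*Proof.* Let $U\in C_c^\infty(I)$ be odd, with $|U|\le1$ and $|U|=1$ on at least nine tenths of $I$. For $\mu>0$, the mean of $(U-i\mu)^{-2}$ equals the mean of $(U^2-\mu^2)/(U^2+\mu^2)^2$. This is negative for $\mu=2$. For $\mu=1/2$ it is at least $\frac9{10}\cdot\frac{12}{25}-\frac4{10}>0$. Hence $U$ and all its positive multiples are unstable, and Theorem 1.1 applies. ∎

The data in Theorem 1.1 are specially prepared. Our second result concerns a robust mechanism. We call $v$ *symmetric* if $v_1$ is odd in $x_1$ and even in $x_2$, and
$$v_2(x_1,x_2,z)=v_1(x_2,x_1,-z).$$
Let $\mathcal Z$ be the space of functions in $C^\infty(\overline I)$ which have mean zero and satisfy the boundary conditions imposed on $v$.

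**Theorem 1.3 (Breakdown for large data).** *Let $f=0$, and let $\Gamma_D=\emptyset$ or $\Gamma_N=\emptyset$. There are a nonempty set $\mathcal U\subset\mathcal Z$, open in the $C^2$-topology, and $R_0>0$ with the following property. If $v_0$ is a symmetric analytic datum with*
$$\partial_1v_{0,1}(0,z)=R\,a_0(z),\qquad a_0\in\mathcal U,\quad R\ge R_0\nu,$$
*then $T_+(v_0)<3/R$. Moreover, the solution has no smooth symmetric continuation to $(0,3/R)$.*

The proof is given in Section 6. An example of such a datum is $v_0=R\,(a_0(z)\sin x_1,\,a_0(-z)\sin x_2)$.

**Remark 1.4.** Theorem 1.1 follows a solution up to its singularity. Theorem 1.3 is of the same type as the results in [4, 12, 23]: it rests on a closed equation along a vertical line. It does not identify the first singularity, and it does not exclude continuations that are neither analytic nor symmetric.

The mathematical theory of the primitive equations goes back to Lions, Temam and Wang [20]. With full viscosity, global strong well-posedness was proved by Cao and Titi [6]. Hieber and Kashiwabara [14] introduced the approach through the hydrostatic Helmholtz projection and the hydrostatic Stokes operator. Hieber, Shao, Simonett and Wilke [15] recently used it to obtain global smooth solutions over closed surfaces. Horizontal viscosity alone suffices for global regularity, by Cao, Li and Titi [5]. For fractional horizontal dissipation in two dimensions, see [1, 19].

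Without any viscosity, smooth solutions can blow up. This is due to Cao, Ibrahim, Nakanishi and Titi [4] and to Wong [23]; see [16] for rotation and [9] for stability.

For the intermediate system (1.1), Renardy [22] proved linear ill-posedness at unstable shear flows. Well-posedness is known locally for convex Gevrey data [17], globally for small analytic data [21], and locally for large analytic data, with a long lifespan under fast rotation for well-prepared data [18]. To our knowledge, it has remained open whether these smooth solutions can form singularities; see the discussion in [18]. The inviscid proofs do not extend, because their reduction leads to the viscous Proudman–Johnson equation, whose solutions are global [7].

Our proof of Theorem 1.1 uses the hydrostatic Helmholtz projection and Stokes operator of [14, 15]. The pressure acts only on the vertical mean, so projecting it out changes a local operator by a weaker term. The nonlinear problem is then solved by maximal regularity and an anisotropic bilinear estimate. We apply this to the linearization at a shear flow, on a line that passes below an unstable eigenvalue. There the operator gains one horizontal derivative, although it has no horizontal viscosity. The idea of obtaining singularities by prescribing unstable modes at the final time comes from the work of Duchon and Robert [11] and Caflisch and Orellana [3] on vortex sheets.

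In Theorem 1.3, the symmetry exchanges the horizontal directions and reverses $z$. Since $p$ does not depend on $z$, this closes a genuinely three-dimensional stagnation-point system. Blow-up for systems of this kind was studied numerically and asymptotically by Grundy and McLaughlin [13]. The squared cosine profile that appears in the proof also occurs for the Prandtl equation [8].

The paper is organized as follows. Section 2 introduces the projection and the Stokes operator, and Section 3 treats local well-posedness. Section 4 contains the maximal regularity estimate. Sections 5 and 6 prove the two theorems.

**Notation.** We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and inner product of $L_2(I;\mathbb C^2)$, and $\bar g$ for the mean of $g$ over $I$. The horizontal Fourier coefficients of $v$ are $\hat v_k$, and $\langle k\rangle=1+|k|$. The norm of $L_2((0,T);L_2(I))$ is denoted by $\|\cdot\|_{L_2L_2}$.

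## 2. The hydrostatic Helmholtz projection and the Stokes operator

On the Fourier mode $k\in\mathbb Z^2$, the hydrostatic Helmholtz projection of [14, 15] is the orthogonal projection
$$
\mathbb P_kg=g-\frac{k\,(k\cdot\bar g)}{|k|^2}\quad(k\ne0),\qquad \mathbb P_0g=g .
$$
Let $X_k$ be its range, and let $Y_k=\{g\in X_k\cap H^1(I):g=0\text{ on }\Gamma_D\}$. The form $\nu(\partial_zg,\partial_z\tilde g)$ on $Y_k$ defines the *hydrostatic Stokes operator*
$$
A_kg=-\nu\mathbb P_k\partial_z^2g,\qquad D(A_k)=\{g\in Y_k\cap H^2(I):\partial_zg=0\text{ on }\Gamma_N\}.
$$
It is self-adjoint and nonnegative in $X_k$, and has compact resolvent. The difference $A_kg+\nu\partial_z^2g$ is independent of $z$. For $k\neq0$ the operators $A_k$ are conjugate under rotations of $\mathbb R^2$, so their estimates are uniform in $k$.

System (1.1) is equivalent to
$$
\partial_t\hat v_k+A_k\hat v_k=-\mathbb P_k\big(f\hat v_k^\perp+B_k(v,v)\big),\qquad \hat v_k(t)\in X_k, \tag{2.1}
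$$
where
$$
B_k(u,v)=i\sum_{l+n=k}\Big[(n\cdot\hat u_l)\,\hat v_n-\Big(\int_{-\pi}^zl\cdot\hat u_l\Big)\partial_z\hat v_n\Big].
$$
The pressure gradient is the part removed by $\mathbb P_k$. Since $H^1(I)\subset L_\infty(I)$,
$$
\|B_k(u,v)\|\le C\sum_{l+n=k}\Big(\|\hat u_l\|_{H^1}\,|n|\|\hat v_n\|+|l|\|\hat u_l\|\,\|\hat v_n\|_{H^1}\Big). \tag{2.2}
$$
By the triangle inequality, (2.2) persists when every mode $k$ carries a weight $e^{\rho|k|}$ or $e^{\rho\langle k\rangle}$ with $\rho\ge0$.

## 3. Local well-posedness

An *analytic datum* is a real field with $\hat v_{0,k}\in Y_k$ and $\|\hat v_{0,k}\|_{H^1}\le Ce^{-\rho|k|}$ for some $C,\rho>0$. An *analytic solution* on $[0,T)$ is a solution of (2.1) such that, on each compact subinterval, this bound holds uniformly and
$$\hat v_k\in C(Y_k)\cap H^1(X_k)\cap L_2(D(A_k)).$$
The next result is of a known type, cf. [18, 21]. We include a proof to cover all boundary conditions.

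**Proposition 3.1.**

(a) *Every analytic datum generates a unique maximal analytic solution.*

(b) *This solution belongs to $C^\infty((0,T_+)\times\overline N)$.*

*Proof.* (a) Take $\rho>0$ smaller than the decay rate of the datum. For $\omega\ge1$ put $T=\rho/(2\omega)$ and $g_k=e^{(\rho-\omega t)\langle k\rangle}\hat v_k$. The linear problem becomes $\partial_tg_k+(\omega\langle k\rangle+A_k)g_k=F_k$. Testing with $(1+A_k)g_k$ and using Duhamel's formula gives
$$
[g_k]:=\sup_{[0,T]}\|g_k\|_{H^1}+\omega^{1/2}\langle k\rangle\|g_k\|_{L_2L_2}\le C\big(\langle k\rangle^{1/2}\|g_k(0)\|_{H^1}+\|F_k\|_{L_2L_2}\big),
$$
with $C$ independent of $\omega$ and $k$.

Use the norm $\sum_k[g_k]$ for solutions and $\sum_k\|F_k\|_{L_2L_2}$ for forces. By (2.2), the Coriolis term and the bilinear term both have operator norm at most $C\omega^{-1/2}$. For large $\omega$, the contraction principle yields a solution.

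If $\rho$ is small, any given analytic solution has $\sum_k[g_k]$ bounded as $\omega\to\infty$. Hence two such solutions with the same value at one time agree for a short time afterwards. This proves uniqueness.

(b) We work on compact subintervals of $(0,T_+)$, with $H^{m/2,m}=H^{m/2}_tL_2\cap L_{2,t}H^m$. All norms below decay exponentially in $k$. By (2.2) and maximal $L_2$-regularity, $\hat v_k\in H^{1,2}$.

Suppose that $\hat v_k\in H^{m/2,m}$ with $m\ge2$, and put $s=(m-1)/2$. Functions in this space are multipliers of $H^{s,m-1}$, so the right side of (2.1) lies in $H^{s,m-1}$. A cutoff and the Fourier transform in time give
$$\hat v_k\in H_t^{s+1}L_2\cap H_t^{s+1/2}H^1\cap H_t^{s}H^2 .$$
Solving the equation for $\partial_z^2\hat v_k$ gives successively $\hat v_k\in H_t^{s+1-j/2}H^j$ for $j\le m+1$. The claim follows by induction on $m$. ∎

## 4. The linearization at an unstable shear flow

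In Sections 4 and 5 all functions are independent of $x_2$. We write $x=x_1$ and identify $k\in\mathbb Z$ with $(k,0)$. For $k\ne0$ the objects of Section 2 do not depend on $k$, and we drop the index. Thus $X=\{g:\bar g_1=0\}$.

For a shear profile $V=(V_1,V_2)\in C^1(\overline I)$, define a bounded operator on $X$ by
$$
L_Vg=\mathbb P\Big(V_1g-\partial_zV\int_{-\pi}^zg_1\Big).
$$
The linearization of $\mathbb P B_k(v,v)$ at $V$ is $ikL_V$. For $k=0$ this term is read as zero. Fix an unstable $U$ and put $L=L_{(U,0)}$.

**Lemma 4.1.**

(a) *$L=S+K$, where $S$ is self-adjoint and $K$ is compact.*

(b) *The number $c_0$ is an eigenvalue of $L$, with an eigenfunction of the form $(\phi_1,0)$.*

(c) *There is $\sigma\in(0,\operatorname{Im}c_0)$ such that no eigenvalue $c$ of $L$ satisfies $|\operatorname{Im}c|=\sigma$.*

*Proof.* (a) Take $Sg=\mathbb P(Ug)$. The remainder contains an integration in $z$ and is compact.

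(b) Put $\psi=(U-c_0)\int_{-\pi}^z(U-c_0)^{-2}$. By (1.2), $\psi(\pm\pi)=0$, so $(\psi',0)\in X$. Moreover $(U-c_0)\psi'-U'\psi=1$, and $\mathbb P(1,0)=0$.

(c) By (a) and the analytic Fredholm theorem, $L$ has at most countably many non-real eigenvalues. ∎

Fix such a $\sigma$ and set
$$G_k=\sigma|k|+ikL+A_k .$$

**Proposition 4.2.** *There are $k_0\geq1$ and $C$ such that $i\tau+G_k:D(A)\to X$ is bijective and*
$$
|\tau|\|g\|+\|(\langle k\rangle+A)g\|\le C\|(i\tau+G_k)g\| \tag{4.1}
$$
*for all $|k|\ge k_0$ and $\tau\in\mathbb R$.*

*Proof.* We first show that $|k|\|g\|\le C\|(i\tau+G_k)g\|$ for large $|k|$. Otherwise there are $|k_n|\to\infty$, $\tau_n\in\mathbb R$ and $g_n\in D(A)$ with
$$\|g_n\|=1,\qquad |k_n|^{-1}(i\tau_n+G_{k_n})g_n\to0 .$$
Take the real part of the inner product with $g_n$. Since $S$ is self-adjoint and $A\ge0$,
$$
\sigma\le\|Kg_n\|+o(1). \tag{4.2}
$$
Pass to a subsequence with $g_n\rightharpoonup g$, and put $c_n=-\tau_n/k_n+i\sigma\operatorname{sgn}k_n$. Then $i\tau_n+G_{k_n}=ik_n(L-c_n)+A$. For $\xi\in D(A)$ we have $|k_n|^{-1}(g_n,A\xi)\to0$, and therefore
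$$((L-c_n)g_n,\xi)\to0 .$$
If $(c_n)$ is unbounded, division by $c_n$ gives $g=0$. Otherwise a subsequence converges to some $c$ with $|\operatorname{Im}c|=\sigma$. Then $Lg=cg$, and again $g=0$. Thus $Kg_n\to0$, contradicting (4.2).

It follows that $\|(i\tau+\langle k\rangle+A)g\|\le C\|(i\tau+G_k)g\|$. This gives (4.1), because $A$ is self-adjoint. Since $A$ has compact resolvent, injectivity implies bijectivity. ∎

For $0<T\le1$ and $g\in C([0,T];Y_k)$, let
$$
|g|_k=\langle k\rangle\|g\|_{L_2L_2}+\sup_{[0,T]}\big(\langle k\rangle^{1/2}\|g\|+\|\partial_zg\|\big).
$$

**Theorem 4.3 (Maximal regularity).** *There are linear operators $\mathcal R_k$ on $L_2((0,T);X_k)$, $k\in\mathbb Z$, such that $g=\mathcal R_kF$ lies in $H^1(X_k)\cap L_2(D(A_k))$ and*
$$
\partial_tg+G_kg=F,\qquad |g|_k\le C\|F\|_{L_2L_2}.
$$
*The constant is independent of $k$ and $T\le1$. The operator $\mathcal R_{-k}$ is the complex conjugate of $\mathcal R_k$.*

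*Proof.* Let $|k|\ge k_0$. Extend $F$ by zero and solve on $\mathbb R$ by the Fourier transform in time. By (4.1) and Plancherel's theorem, $\partial_tg$ and $(\langle k\rangle+A)g$ are bounded in $L_2(\mathbb R;X)$ by $C\|F\|_{L_2L_2}$. Furthermore,
$$
\sup_t\big(\langle k\rangle\|g\|^2+\nu\|\partial_zg\|^2\big)\le2\int_{\mathbb R}\|\partial_tg\|\,\|(\langle k\rangle+A)g\|\,dt .
$$
For the finitely many remaining $k$, solve forward from $g(0)=0$. Here $G_k$ is a bounded perturbation of $A_k$, so the usual maximal $L_2$-regularity applies. ∎

No initial value is prescribed for large $|k|$. This is why the estimate is compatible with ill-posedness.

## 5. Blow-up of the vertical velocity

*Proof of Theorem 1.1.* The proof has five steps. It uses three small parameters $\delta,T,\eta$, chosen in this order. The constants in Steps 1–3 do not depend on them.

**Step 1: Reformulation.** Let $V(t,z)$ solve
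$$\partial_tV-\nu\partial_z^2V+fV^\perp=0,\qquad V(0)=(U,0),$$
with the given boundary conditions. It solves (1.1). Since $U$ has compact support, $V(t)\to(U,0)$ in $C^\infty(\overline I)$ as $t\to0$.

We seek $v=V+u$ with
$$\hat u_k(t)=e^{-\sigma|k|(T-t)}g_k(t),\qquad 0\le t\le T .$$
Then (2.1) becomes
$$
\partial_tg_k+G_kg_k=-\mathcal M_kg_k-\mathcal N_k(g,g), \tag{5.1}
$$
where
$$
\mathcal M_kg_k=ik(L_{V(t)}-L)g_k+f\mathbb P_kg_k^\perp,\qquad \mathcal N_k(g,g)=e^{\sigma|k|(T-t)}\mathbb P_kB_k(u,u).
$$

Put $r=\gamma+1/2>1$. Let $\mathbb E$ be the real Banach space of sequences $g_k\in C([0,T];Y_k)$, with $g_{-k}$ conjugate to $g_k$, normed by
$$\|g\|_{\mathbb E}=\sup_k\langle k\rangle^r|g_k|_k .$$
For forces put $\|F\|_{\mathbb F}=\sup_k\langle k\rangle^r\|F_k\|_{L_2L_2}$.

By (2.2), $\|\mathcal N_k(g,\tilde g)\|_{L_2L_2}\le C\sum_{l+n=k}|g_l|_l|\tilde g_n|_n$. Since $r>1$, we have $\sum_{l+n=k}\langle l\rangle^{-r}\langle n\rangle^{-r}\le C\langle k\rangle^{-r}$. Hence
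$$
\|\mathcal N(g,\tilde g)\|_{\mathbb F}\le C\|g\|_{\mathbb E}\|\tilde g\|_{\mathbb E},\qquad \|\mathcal Mg\|_{\mathbb F}\le C\vartheta(T)\|g\|_{\mathbb E}, \tag{5.2}
$$
where $\vartheta(T)=\sup_{t\le T}\|V(t)-V(0)\|_{C^1}+|f|\sqrt T$ tends to zero with $T$.

**Step 2: An approximate solution.** By Lemma 4.1(b) and density, there is $\phi=(\phi_1,0)\in X\cap C_c^\infty(I)$ with
$$\|\phi\|=1,\qquad\|(L-c_0)\phi\|\le\delta .$$
Choose $k_1\ge1$ with $\|A\phi\|\le\delta k_1$ and $\|\partial_z\phi\|^2\le k_1$. Define
$$
g^0_k(t)=\eta\,k^{-1-\gamma}e^{(\sigma+ic_0)k(T-t)}\phi,\qquad k\ge k_1 .
$$
Extend this by conjugation to $k\le-k_1$, and by zero to $|k|<k_1$.

Since $\sigma<\operatorname{Im}c_0$, the exponential has modulus at most one and $L_2(0,T)$-norm at most $Ck^{-1/2}$. For $k\geq k_1$ the residual is
$$F^0_k:=(\partial_t+G_k)g_k^0=\big(ik(L-c_0)+A\big)g^0_k .$$
Consequently,
$$
\|g^0\|_{\mathbb E}\le C\eta,\qquad\|F^0\|_{\mathbb F}\le C\delta\eta. \tag{5.3}
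$$

**Step 3: The exact solution.** On the ball $\|g-g^0\|_{\mathbb E}\le\eta/2$, consider
$$
\mathcal T(g)=g^0-\mathcal R\big(F^0+\mathcal Mg+\mathcal N(g,g)\big).
$$
By Theorem 4.3, (5.2) and (5.3),
$$\|\mathcal T(g)-g^0\|_{\mathbb E}\le C(\delta+\vartheta(T)+\eta)\,\eta,$$
and the Lipschitz constant of $\mathcal T$ is at most $C(\vartheta(T)+\eta)$. For small $\delta,T,\eta$, the map is a contraction of the ball. Its fixed point solves (5.1). If $f=0$, the iteration preserves the condition that the second component vanishes.

The field $v=V+u$ is an analytic solution on $[0,T)$. It is continuous on $[0,T]\times\overline N$, because $\sum_k\sup_t\|g_k\|_{H^1}<\infty$.

**Step 4: The blow-up rate.** We have $\|\hat w_k\|_{L_\infty}\le C|k|\|\hat u_k\|$ and $\|g_k(t)\|\le C\eta\langle k\rangle^{-1-\gamma}$. Therefore
$$
\|w(t)\|_{L_\infty}\le C\eta\sum_{k\ge1}k^{-\gamma}e^{-\sigma k(T-t)}\le C\eta\,(T-t)^{\gamma-1}.
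$$

For the lower bound, let $\phi_1^*$ be the complex conjugate of $\phi_1$. Integration by parts gives
$$
\Psi(t,x):=\int_Iw\,\partial_z\phi_1^*\,dz=\sum_kik\,(\hat u_k(t),\phi)\,e^{ikx}.
$$
Since $\|g-g^0\|_{\mathbb E}\le\eta/2$,
$$
\Big|\eta^{-1}k^{1+\gamma}(\hat u_k(t),\phi)-e^{ikc_0(T-t)}\Big|\le\tfrac12,\qquad k\ge k_1 .
$$
Let $n$ be the integer part of $(12|c_0|(T-t))^{-1}$, and take $t$ so close to $T$ that $n\ge k_1$. For $n\le k\le3n$ we have $|e^{ikc_0(T-t)}-1|\le1/4$, so
$$\operatorname{Re}(\hat u_k(t),\phi)\ge\tfrac14\eta\,k^{-1-\gamma}.$$
The numbers $\theta_k=(1-|k-2n|/n)_+$ sum to $n$. They are the Fourier coefficients of a modulated Fejér kernel, which has norm one in $L_1(dx/2\pi)$. Hence
$$
\|\partial_z\phi\|_{L_1}\|w(t)\|_{L_\infty}\ge\|\Psi(t)\|_{L_\infty}\ge\operatorname{Re}\sum_k\theta_kk\,(\hat u_k(t),\phi)\ge\frac{\eta}{12}\,n^{1-\gamma}.
$$
This is the required lower bound.

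**Step 5: The initial datum.** Put $v_0=v(T/2)$ and shift time. By Proposition 3.1, the shifted solution is smooth up to the initial time and is the unique analytic solution with datum $v_0$. By Step 4, $T_+(v_0)=T/2$.

Apply the induction in Proposition 3.1(b) to the equation for $u$. All its terms are linear or quadratic in $u$, so it gives $\|u(T/2)\|_{C^m}\le C(m,T)\eta$. Now choose $T<\varepsilon$ with $\|V(T/2)-(U,0)\|_{C^m}<\varepsilon/2$, and then take $\eta$ small. ∎

**Remark 5.1.** Theorem 1.1 remains true if a horizontal dissipation $\kappa(-\Delta_H)^{s/2}v$ with $0<s<1$ is added to (1.1). Indeed,
$$|k|^s\|g\|_{L_2L_2}\le T^{(1-s)/2}|g|_k,$$
so the new term can be included in $\mathcal M$. In Proposition 3.1 it is treated like the Coriolis term.

## 6. Breakdown for large data

### 6.1. Reduction to the axis

Under the assumptions of Theorem 1.3, the symmetries preserve (1.1). By uniqueness, the analytic solution is symmetric.

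Every symmetric solution vanishes on the axis $x=0$, and there $\nabla_Hv=\operatorname{diag}(a(t,z),a(t,-z))$. Differentiate the equation for $v_1$ in $x_1$, and put $q(t)=-\partial_1^2p(t,0)$. This gives
$$
\partial_ta+w\partial_za+a^2-\nu\partial_z^2a=q(t),\qquad w=-\int_0^z\big(a(t,\xi)+a(t,-\xi)\big)d\xi,\qquad\bar a=0, \tag{6.1}
$$
with Dirichlet or Neumann conditions. A *solution on $[0,T)$* means
$$a\in C([0,T)\times\overline I)\cap C^\infty((0,T)\times\overline I),\qquad q\in L_{1,\rm loc}([0,T)).$$

**Proposition 6.1.** *There are a nonempty $C^2$-open set $\mathcal U\subset\mathcal Z$ and $\nu_0>0$ such that, for $\nu\le\nu_0$, every solution of (6.1) on $[0,T)$ with $a(0)\in\mathcal U$ has $T<3$.*

*Proof of Theorem 1.3.* An analytic solution has $a\in H^1(L_2)\cap L_2(H^2)$ near $t=0$, so $q$ is integrable there. Thus the analytic solution, and any smooth symmetric continuation of it, gives a solution of (6.1). The function $R^{-1}a(t/R,z)$ solves (6.1) with viscosity $\nu/R$. Apply Proposition 6.1 with $R_0=1/\nu_0$. ∎

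### 6.2. A priori estimates

We now prove Proposition 6.1. We fix a small $\varepsilon>0$, and then take $\nu$ small depending on $\varepsilon$. Constants in $O(\cdot)$ are absolute, while $C_\varepsilon$ may depend on $\varepsilon$. Put
$$
W=[\varepsilon,\pi-\varepsilon],\qquad Q=\overline I\setminus(\varepsilon,\pi-\varepsilon),\qquad b(z)=\frac{\cosh(z/\varepsilon^3)}{\cosh(\pi/\varepsilon^3)} .
$$

**The data.** Choose $\alpha_1\in C_c^\infty((0,\pi))$ with $0\le\alpha_1\le\sin^2z$ and $\alpha_1=\sin^2z$ on $W$. In the Dirichlet case, let $0\le\chi_0\le1$ be a smooth cutoff, equal to one near $\pm\pi$ and supported in $|z|>\pi-\varepsilon$. In the Neumann case, let $\chi_0=0$. Define
$$a_*=h_*-\alpha_1-h_*\chi_0b,$$
where the constant $h_*=\frac14+O(\varepsilon^3)$ is determined by $\bar a_*=0$. Then $a_*\in\mathcal Z$. The set $\mathcal U$ will be a small $C^2$-neighborhood of $a_*$, depending only on $\varepsilon$.

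**New unknowns.** Let $h$ solve $h'+h^2=q$ with $h(0)=h_*+\|a(0)-a_*\|_{L_\infty}$. Put
$$
\alpha=h-a,\qquad\beta(t,z)=\alpha(t,-z),\qquad\mathcal D=\partial_t+w\partial_z-\nu\partial_z^2 .
$$
The pressure then disappears:
$$
\begin{gathered}
\mathcal D\alpha=\alpha(\alpha-2h),\qquad\mathcal D\beta=\beta(\beta-2h),\\
w=\int_0^z(\alpha+\beta)-2hz,\qquad2\pi h=\int_0^\pi(\alpha+\beta).
\end{gathered}\tag{6.2}
$$
At a Dirichlet boundary $\alpha=h$. Since $\alpha(0)\ge0$, the maximum principle gives $\alpha\ge0$ as long as $h>0$. By interior parabolic regularity, all $\partial_z^n\alpha$ and $\partial_t\partial_z^n\alpha$ are continuous for $z\in I$, up to $t=0$.

Let $M(t)=\max_W\alpha(t,\cdot)$, and define
$$
\Phi'=2h\Phi,\qquad\lambda'=(2h-M/2)\lambda,\qquad\Phi(0)=\lambda(0)=1 .
$$
Call a time *admissible* if $h>0$, $\alpha>0$ on $W$, and $M$ is attained only at one interior point $z_*$, with $\partial_z^2\alpha(z_*)<0$. At such times we write
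$$
\alpha=M\cos^2y\quad\text{on }W,\qquad|y|<\pi/2,\qquad\operatorname{sgn}y=\operatorname{sgn}(z-z_*).
$$
By Taylor's formula at $z_*$, the function $y$ is smooth in $z$, and its $z$-derivatives are $C^1$ in $t$. Fix $0\le\varrho\in C_c^\infty((\frac12,1))$ with integral one, and set
$$
J=\partial_zy,\qquad J_*=J(t,z_*),\qquad j=J/\lambda,\qquad\zeta=\int\varrho\,(z-y/\lambda)\,dz .
$$

Evaluating (6.2) at $z_*$ gives $M'=M(M-2h-2\nu J_*^2)$. Hence
$$
\big(\log(M\lambda^2/\Phi)\big)'=-2\nu J_*^2. \tag{6.3}
$$
Next compare the identities
$$\mathcal D(\alpha/M)=(\alpha/M)(\alpha-M+2\nu J_*^2),\qquad \mathcal D\cos^2y=-\sin2y\,\mathcal Dy+2\nu J^2\cos2y .$$
They give
$$
\mathcal Dy=\tfrac M4\sin2y+\nu H,\qquad H=(J^2-J_*^2)\cot y-J^2\tan y. \tag{6.4}
$$
The function $H$ is smooth across $z_*$. Differentiating (6.4), and using $\partial_zw=M\cos^2y+\beta-2h$, we obtain
$$
\mathcal Dj=-\beta j+\frac\nu\lambda\,\partial_zH. \tag{6.5}
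$$
The terms containing $M$ and $h$ have cancelled. This is the reason for introducing $y$.

**The bootstrap.** For $z\in W$ let $d=\operatorname{dist}(z,\partial W)$. Let $0\le\chi\le1$ be smooth, equal to one on $[0,\varepsilon^2]$ and zero on $[2\varepsilon^2,\infty)$. Put
$$
\ell=\frac{\nu^{3/4}}{\Phi},\qquad E=\frac{\chi(d)\,\ell}{(\ell+d)^2}.
$$
Then $\int_WE\le2$, $E\le(\ell+d)^{-1}$, and $E=1/\ell$ on $\partial W$. We claim that all times $t<\min(T,3)$ are admissible, and that
$$
\begin{aligned}
&\text{(a)}&&|\lambda-1|,\quad|\zeta-\pi/2|,\quad|M\lambda^2/\Phi-1|<\varepsilon^2,\\
&\text{(b)}&&\alpha<\tfrac14\Phi\,(10\varepsilon^2+b)\quad\text{on }Q,\\
&\text{(c)}&&\beta<\varepsilon^4(1+t)+\nu^{3/4}E\quad\text{on }W,\\
&\text{(d)}&&|j-1|<\varepsilon^4(1+10t+E)\quad\text{on }W .
\end{aligned}
$$
If $a(0)=a_*$, then initially $M=1$, $y=z-\pi/2$ and $\beta=0$ on $W$, and (b) holds by construction. Thus the claim holds at $t=0$ when $\mathcal U$ is small. Suppose that it first fails at $t_1<\min(T,3)$.

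**Step 1: The shape of the solution.** Let $t<t_1$. Integrating (d) and using the definition of $\zeta$ gives
$$
y=\lambda(z-\zeta)+O(\varepsilon^4)=z-\pi/2+O(\varepsilon^2)\quad\text{on }W. \tag{6.6}
$$
By (c), $\int_W\beta=O(\varepsilon^4)$. By (b), the integral of $\alpha+\beta$ over $[0,\pi]\setminus W$ is $O(\varepsilon^3\Phi)$. Note also that $\Phi\ge1$.

The zeros $\zeta\pm\pi/(2\lambda)$ of $\cos^2(\lambda(z-\zeta))$ lie within $O(\varepsilon)$ of $\partial W$. The integrals of this function between them and $\partial W$ are therefore $O(\varepsilon^3)$. Now (6.2) yields
$$
h=\frac M{4\lambda}+O(\varepsilon^3\Phi), \tag{6.7}
$$
$$
w=\Big(\frac M2-2h\Big)(z-\zeta)+2h\Big(\frac\pi2-\zeta\Big)+\frac M{4\lambda}\sin2y+O(\varepsilon^3\Phi)\quad\text{on }W. \tag{6.8}
$$
Together with (a), these give
$$
\begin{gathered}
|4h/\Phi-1|\le5\varepsilon^2,\qquad\alpha\le2\varepsilon^2\Phi\ \text{ on }\partial W,\\
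w=-\tfrac14\Phi\sin2z+O(\varepsilon^2\Phi)\ \text{ on }W .
\end{gathered}\tag{6.9}
$$
On all of $I$, the functions $\alpha$, $w$ and $\partial_zw$ are $O(\Phi)$.

Since $-\min_Wa=M-h\ge\Phi/2$, both $\Phi$ and $h$ stay bounded up to $t_1$. By (6.6) and (d), $\cos y\ge\varepsilon/2$ and $|y|\ge|z-z_*|/2$ on $W$. Hence $t_1$ and nearby times are admissible. At $t_1$, (a)–(d) hold with $\le$ in place of $<$. It remains to exclude equality.

**Step 2: Inequality (a).** By (6.7),
$$\lambda'=\tfrac M2(1-\lambda)+O(\varepsilon^3\Phi).$$
On the support of $\varrho$ we have $j=1+O(\varepsilon^4)$ and $H=O(1)$. Also $\int\varrho\,\partial_z^2y=-\int\varrho'J=O(1)$. Thus (6.4), (6.6) and (6.8) give
$$
\begin{aligned}
\zeta'&=\int\varrho\Big(wj-\frac M{4\lambda}\sin2y+\Big(2h-\frac M2\Big)\frac y\lambda\Big)dz+O(\nu)\\
&=2h\Big(\frac\pi2-\zeta\Big)+O(\varepsilon^3\Phi).
\end{aligned}
$$
So $|\lambda-1|$ and $|\zeta-\pi/2|$ are strictly decreasing whenever they equal $\varepsilon^2$, and they cannot reach that value. By (6.3), $M\lambda^2/\Phi=M(0)+O(\nu)$. This settles the third inequality.

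**Step 3: Inequality (b).** Let $\alpha^+$ be the right side of (b). By (6.9), equality is impossible on $\partial W$ and at a Dirichlet boundary. At a Neumann boundary, $\alpha-\alpha^+$ has negative outward derivative and so has no maximum.

At an interior point of contact, $\mathcal D\alpha^+\le\mathcal D\alpha\le0$, because $0\le\alpha\le2h$ there. On the other hand,
$$
\frac4\Phi\,\mathcal D\alpha^+=2h(10\varepsilon^2+b)+wb'-\nu\varepsilon^{-6}b .
$$
If $\pi-|z|\ge\varepsilon^2$, then $wb'=O(\Phi\varepsilon^{-3}e^{-1/\varepsilon})$.

If $\pi-|z|\le\varepsilon^2$, then (b) and (6.9) give $\partial_zw=\alpha+\beta-2h\le C\varepsilon^2\Phi$. We have $w(\pm\pi)=0$, $zb'\ge0$ and $|b'|\le\varepsilon^{-3}b$. It follows that $wb'\ge-C\varepsilon\Phi b$.

Since $2h\ge\Phi/3$, in both cases $\mathcal D\alpha^+>0$, a contradiction.

**Step 4: The barrier $E$ and inequality (c).** For $d\le\varepsilon^2$, (6.9) shows that $w$ points towards the nearer end of $W$, with $|w|\ge\varepsilon\Phi/4$. In this region,
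$$
\partial_tE\ge-2hE,\qquad w\partial_zE\ge\frac{\varepsilon\Phi E}{2(\ell+d)},\qquad\nu\partial_z^2E\le\frac{6\nu^{1/4}\Phi E}{\ell+d}.
$$
For $d\ge\varepsilon^2$, both $\mathcal DE$ and $\Phi E/(\ell+d)$ are bounded in modulus by $C_\varepsilon\Phi\ell$. Therefore
$$
\mathcal DE\ge\frac{\varepsilon\Phi E}{4(\ell+d)}-C_\varepsilon\nu^{3/4}\quad\text{on }W. \tag{6.10}
$$

Since $-W\subset Q$, (b) gives $0\le\beta\le2h<\Phi$ on $W$. Thus $\mathcal D\beta\le0$. The right side $\beta^+$ of (c) exceeds $\Phi$ on $\partial W$, and $\mathcal D\beta^+>0$ by (6.10). Equality in (c) is therefore impossible.

**Step 5: Inequality (d) on $\partial W$.** Let $z_1\in\partial W$ and $\Phi_1=\Phi(t_1)$. Let $Z'=w(t,Z)$ with $Z(t_1)=z_1$. For $t\ge0$ with $0\le t_1-t\le c\varepsilon/\Phi_1$ and $c$ small, this curve stays at distance at least $\varepsilon/2$ from $\pm\pi$. Introduce the variables
$$\tau=\Phi_1(t-t_1),\qquad\xi=(\Phi_1/\nu)^{1/2}(z-Z(t)).$$
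On $|\xi|<1$, the function $\alpha/\Phi_1$ is bounded. It solves a heat equation with bounded drift and potential, because $|\partial_zw|+|\alpha-2h|\le C\Phi_1$. If this cylinder reaches $t=0$, the initial value is bounded in $C^2$.

The interior parabolic gradient estimate [10, Chapter IV] now gives $|\partial_z\alpha(t_1,z_1)|\le C_\varepsilon\Phi_1^{3/2}\nu^{-1/2}$. Since $|\sin2y|\ge\varepsilon$ at this point,
$$|j-1|\le C_\varepsilon(\Phi_1/\nu)^{1/2}<\varepsilon^4\Phi_1\nu^{-3/4}=\varepsilon^4E .$$

**Step 6: Inequality (d) in the interior.** Let $P=\varepsilon^4(1+10t+E)$. Suppose that $\pm(j-1)=P$ at an interior point at time $t_1$. There
$$
\partial_zj=\pm\varepsilon^4\partial_zE,\qquad\pm\mathcal Dj\ge\mathcal DP\ge9\varepsilon^4+\frac{\varepsilon^5\Phi E}{4(\ell+d)}. \tag{6.11}
$$
By (c), $\beta\le\Phi$ and $|j|\le2+\varepsilon^4E$, we also have
$$\beta|j|\le8\varepsilon^4+2\varepsilon^4\Phi E .$$

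Suppose first that $d\le2\varepsilon^2$. Then $|\sin y|$ and $\cos y$ are bounded below in terms of $\varepsilon$. Since $|\partial_zE|\le2E/(\ell+d)+C_\varepsilon\ell$,
$$
\frac\nu\lambda|\partial_zH|\le C_\varepsilon\nu\big(1+|j|^3+|j||\partial_zj|\big)\le C_\varepsilon\nu+\frac{C_\varepsilon\nu E}{(\ell+d)^2}.
$$
We have $\nu/(\ell+d)\le\nu^{1/4}\Phi$ and $\ell+d\le3\varepsilon^2$. Hence (6.5) gives
$$
|\mathcal Dj|\le8\varepsilon^4+C_\varepsilon\nu+\big(6\varepsilon^6+C_\varepsilon\nu^{1/4}\big)\frac{\Phi E}{\ell+d},
$$
which contradicts (6.11).

Suppose now that $d>2\varepsilon^2$. Then $E$ vanishes near the point of contact and near $z_*$. At the point of contact we thus have
$$J>0,\qquad\partial_zJ=0,\qquad\pm\partial_z^2J\le0,\qquad\pm(J-J_*)\ge0 .$$
Moreover,
$$
\partial_z\big((J^2-J_*^2)\cot y\big)=
\begin{cases}-J(J^2-J_*^2)/\sin^2y,&z\ne z_*,\\ \partial_z^2J,&z=z_* .\end{cases}
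$$
In either case this term, multiplied by $\pm1$, is nonpositive. The other term in $\partial_zH$ is $-J^3/\cos^2y$, which is bounded by $C_\varepsilon$. Therefore $\pm\mathcal Dj\le8\varepsilon^4+C_\varepsilon\nu$, again contradicting (6.11). This proves the claim.

**Step 7: Conclusion.** By (6.9),
$$\Phi'=2h\Phi\ge\tfrac12(1-5\varepsilon^2)\Phi^2\quad\text{on }[0,\min(T,3)),\qquad\Phi(0)=1 .$$
Since $\Phi$ is finite on this interval, $T\le2/(1-5\varepsilon^2)<3$. This proves Proposition 6.1. ∎

The maximum principles used above are the classical ones; see [2].
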